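\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Waist of the sphere in the sense of majorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C23, 28A75, 26D15, 31B15, 55M10}
\keywords{waist inequality, majorization, Riesz capacity, covering dimension}

\begin{abstract}
We prove that every continuous map from $S^n$ to a space of dimension $m<n$ has a fiber carrying a probability measure whose convolution with any convex kernel is majorized by the same convolution for the equator $S^{n-m}$. This contains the waist theorems of Gromov and Karasev--Volovikov, gives their equality case, and yields sharp bounds for capacity and entropy. The analogous statement for monotone kernels is false.
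\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be the uniform probability measure on the unit sphere $S^n\subset\mathbb R^{n+1}$, and let $U_\epsilon(Z)$ be the set of points at geodesic distance less than $\epsilon$ from $Z$. By the waist theorem of Gromov~\cite{gr2003,mem2011}, a continuous map $S^n\to\mathbb R^m$ has a fiber $Z$ such that
\begin{equation}
\label{waist}
\mu U_\epsilon(Z)\ge \mu U_\epsilon(S^{n-m})\quad\text{for all }\epsilon>0.
\end{equation}
Karasev and Volovikov~\cite{kv2013} replaced $\mathbb R^m$ by an arbitrary $m$-manifold, assuming for $m=n$ that the degree modulo $2$ vanishes. Non-sharp waist inequalities for maps to polyhedra can be found in~\cite[Section~7]{ahk2019} and~\cite{host2026}.

We show that \eqref{waist} is a limiting case of a rearrangement inequality. For a measure $\sigma$ on $S^n$ and a \emph{kernel}, that is, a continuous function $K\colon[-1,1]\to\mathbb R$, put
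$$
K*\sigma(x)=\int K(\langle x,a\rangle)\,d\sigma(a).
$$
Throughout the paper $1\le m\le n$ and $k=n-m$. The coordinates in $\mathbb R^{n+1}$ are $x_0,\ldots,x_n$, and $\sigma_k$ is the uniform probability measure on $S^k=S^n\cap\mathbb R^{k+1}$. Dimension means covering dimension.

\begin{thm}
\label{main}
Let $h\colon S^n\to Y$ be a continuous map to a metrizable space of dimension at most $m$. If $m=n$, assume that $Y$ is a connected $n$-manifold and $h$ is not a homotopy equivalence. Then some fiber $Z=h^{-1}(z)$ carries a probability measure $\sigma$ such that
\begin{equation}
\label{major}
\int_{S^n}\Phi(K*\sigma)\,d\mu\le\int_{S^n}\Phi(K*\sigma_k)\,d\mu
\end{equation}
for all convex kernels $K$ and all convex functions $\Phi\colon\mathbb R\to\mathbb R$.

If equality holds for one pair in which $K$ is not affine and $\Phi$ is strictly convex, then $\sigma$ is the uniform measure on a great $k$-sphere.
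\end{thm}

In other words, $K*\sigma$ is majorized by $K*\sigma_k$ in the sense of Hardy, Littlewood and P\'olya, with one measure $\sigma$ serving all $K$. For $K(s)=(s-\cos\epsilon)_+$ the function $K*\sigma$ vanishes outside $U_\epsilon(Z)$, and \eqref{waist} follows by comparing only the measures of the two zero sets. For $m=n$ the theorem covers maps of every degree other than $\pm1$, and the identity map shows that this exception is needed.

The proof also gives a remainder term in \eqref{waist}.

\begin{thm}
\label{stable}
There are constants $\kappa_k>0$, depending only on $k$, such that the fiber $Z$ in Theorem~\ref{main} can be chosen to satisfy in addition
$$
\mu U_\epsilon(Z)\ge\mu U_\epsilon(S^k)+\kappa_k\min_\Sigma\int_{U_\epsilon(Z)}\left(1-\frac{\cos^2\dist(x,\Sigma)}{\cos^2\epsilon}\right)_+d\mu(x)
$$
for all $0<\epsilon<\pi/2$, where $\Sigma$ runs over the great $k$-spheres. Unless $Z$ is itself a great $k$-sphere, \eqref{waist} is strict for every $\epsilon<\pi/2$.
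\end{thm}

Other kernels give other sharp bounds for the same fiber.

\begin{cor}
\label{capacity}
Let $Z$ and $\sigma$ be as in Theorem~\ref{main}.

1) For every $0<\alpha<k$, the capacity of $Z$ with respect to the Riesz kernel $|x-a|^{-\alpha}$ is at least that of $S^k$. For $k\ge1$ the same is true of the logarithmic capacity.

2) Let $\gamma_t$ be the centered Gaussian density on $\mathbb R^{n+1}$ with covariance $tI$. For every $t>0$, the Euclidean convolution of $\gamma_t$ with $\sigma$ has no smaller entropy, and no larger $L^p$-norms $(1\le p\le\infty)$, than its convolution with $\sigma_k$.
\end{cor}

No bound on capacity follows from \eqref{waist} alone. Indeed, the union of a sufficiently fine finite net and a countable compact set of lower Minkowski dimension greater than $k$ satisfies \eqref{waist} and has capacity zero.

The classical rearrangement inequality on the sphere~\cite{bt1976} holds for all increasing kernels, so it is natural to ask for \eqref{major} in that generality. This is impossible, even if the fiber and the measure are allowed to depend on $K$ and $\Phi$.

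\begin{thm}
\label{counter}
For $1\le m<n$ there exist a quadratic map $h\colon S^n\to\mathbb R^m$ and an increasing analytic kernel $K$ such that every probability measure $\sigma$ on every fiber of $h$ satisfies
$$
\int_{S^n}(K*\sigma)^2\,d\mu>\int_{S^n}(K*\sigma_k)^2\,d\mu.
$$
\end{thm}

We use neither convex partitions nor equivariant cohomology. If no fiber were large, we could move a constant map $Y\to S^n$ in many short steps until it avoided all the fibers, which is topologically impossible. The steps are controlled by supersolutions of a degenerate heat equation.

This scheme was suggested by Klartag's use of stochastic localization for neighborhoods of analytic sets~\cite{kl2018}, and by the descriptions of mean curvature flow through level sets, martingales and games~\cite{as1996,st2003,ks2006}. An avoidance statement also underlies~\cite{host2026}. The passage from volumes of neighborhoods to majorization of convolutions has a counterpart in the work of Aishwarya and Li on the Kneser--Poulsen problem~\cite{al2025}.

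\section{The corresponding theorems on balanced measures}

We split Theorem~\ref{main} into a topological and an analytic statement, linked by the following definitions. The symbols $\nabla$ and $\nabla^2$ denote the gradient and the Hessian on $S^n$, and $\tr_L$ is the trace of the restriction of a quadratic form to a subspace $L$.

\begin{defn}
Let $k\ge1$. A function $u(a,t)$ on $S^n\times[0,\infty)$ is a \emph{$k$-barrier} if $u$, $\nabla u$, $\nabla^2u$ and $\partial_tu$ are continuous and

1) $\partial_tu\ge\tr_L\nabla^2u$ at every point $(a,t)$, for every $k$-dimensional subspace $L\subset T_aS^n$;

2) $\limsup_{t\to\infty}\max_a u(a,t)\le0$.
\end{defn}

The first condition says that $u$ is a supersolution of the heat equation on every great $k$-sphere. The $k$-barriers form a convex cone.

\begin{defn}
For $k\ge1$, a probability measure $\sigma$ on $S^n$ is \emph{$k$-balanced} if $\int u(a,0)\,d\sigma(a)\le0$ for every $k$-barrier $u$. It is \emph{$0$-balanced} if $\int a\,d\sigma(a)=0$.
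\end{defn}

\begin{thm}
\label{existence}
Let $X$ be a compact metrizable space and let $\pi\colon X\to S^n$ be a continuous map that is not null-homotopic. Let $h\colon X\to Y$ be a continuous map to a metrizable space of dimension at most $m<n$. Then for some $z\in Y$ the set $\pi(h^{-1}(z))$ carries a $k$-balanced measure.
\end{thm}

The analytic statement needs some notation. The letter $\Pi$ always denotes a $(k+1)$-dimensional linear subspace of $\mathbb R^{n+1}$, and $x_\Pi$ is the orthogonal projection of $x$ to $\Pi$. Thus $|x_\Pi|=\cos\dist(x,S^n\cap\Pi)$. For $0<c<1$ and a measurable set $A\subseteq S^n$ put
$$
T_c(\Pi)=\{x\in S^n:|x_\Pi|>c\},\qquad D_c(A)=\min_\Pi\int_A\left(1-\frac{|x_\Pi|^2}{c^2}\right)_+d\mu(x),
$$
and write $T_c=T_c(\mathbb R^{k+1})$. For a convex kernel $K$ put $q(\xi)=K(c\xi)$ and
$$
\psi(c)=\int K(ca_0)\,d\sigma_k(a),\qquad I_c(K)=\int_{-1}^1\omega(\xi)\,dq'(\xi),\qquad\omega(\xi)=(1-\xi^2)^{(k+2)/2}.
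$$
Here $dq'$ is the second derivative of $q$, a nonnegative measure. So $I_c(K)\ge0$, with equality only if $K$ is affine on $[-c,c]$.

\begin{thm}
\label{comparison}
There are constants $\kappa_k>0$, depending only on $k$, with the following property. Let $0\le k<n$, let $\sigma$ be a $k$-balanced measure and $K$ a convex kernel. Let $0<c<1$ and $\lambda=\psi(c)$. Then for every measurable $A\subseteq S^n$
\begin{equation}
\label{comp}
\int_A(K*\sigma-\lambda)\,d\mu+\kappa_kI_c(K)D_c(A)\le\int_{T_c}(K*\sigma_k-\lambda)\,d\mu.
\end{equation}
\end{thm}

\begin{rem}
The conclusions of Theorems~\ref{main} and~\ref{stable} will be derived for any $k$-balanced measure $\sigma$ and any compact set $Z$ carrying it. Hence they also hold for the set $\pi(h^{-1}(z))$ in Theorem~\ref{existence}.

Another example is the normalized volume $\sigma$ of a closed $k$-dimensional minimal submanifold $N\subset S^n$. There $\tr_{TN}\nabla^2u=\Delta_Nu$, so $\int u(a,t)\,d\sigma(a)$ is nondecreasing in $t$ for every barrier, and $\sigma$ is balanced. In this case \eqref{major} is related to the tube estimate of~\cite{hk1978}, the heat kernel comparison of~\cite{cly1984}, and the comparison of integrals of functions of one coordinate in~\cite{gp2024}.
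\end{rem}

\section{Topological facts}

\subsection{A choice of directions}

The dimension of the target enters through one classical fact~\cite[Theorem~VI.1]{hw1941}. If $Y$ is compact metrizable and $\dim Y\le m$, then every continuous map $Y\to\mathbb R^{m+1}$ is a uniform limit of continuous maps without zeros.

\begin{lem}
\label{direction}
Let $Y$ be compact metrizable with $\dim Y\le m$. Let $w\colon Y\to\mathbb R^{n+1}$ be continuous, and let $Q(y)$ be a continuous family of symmetric operators on $\mathbb R^{n+1}$, each with at least $m+1$ negative eigenvalues. Then for every $\eta>0$ there is a continuous map $v\colon Y\to S^n$ such that $\langle w(y),v(y)\rangle\le\eta$ and $v(y)$ lies in the sum of the negative eigenspaces of $Q(y)$.
\end{lem}

\begin{proof}
Let $R(y)=(-Q(y))_+$ be the positive part of $-Q(y)$. This operator is positive semidefinite and continuous in $y$, and its image is the sum of the negative eigenspaces of $Q(y)$. Its rank is at least $m+1$. So there are finitely many closed sets $Y_j$ covering $Y$ and linear maps $B_j\colon\mathbb R^{n+1}\to\mathbb R^{m+1}$ such that $F_j(y)=B_jR(y)$ is surjective for $y\in Y_j$.

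Let $O_j\subset C(Y,\mathbb R^{n+1})$ consist of the maps $\tilde w$ for which $F_j\tilde w$ has no zeros on $Y_j$. This set is open. It is also dense. Indeed, for any $\tilde w$ there is an arbitrarily small continuous $e\colon Y_j\to\mathbb R^{m+1}$ such that $F_j\tilde w+e$ has no zeros, and we may add to $\tilde w$ a small continuous extension of $F_j^*(F_jF_j^*)^{-1}e$ to $Y$.

Choose $\tilde w\in\bigcap_jO_j$ with $|\tilde w-w|\le\eta$. Then $R\tilde w$ has no zeros, and we put $v=-R\tilde w/|R\tilde w|$. Since $\langle\tilde w,v\rangle\le0$, we get $\langle w,v\rangle\le\eta$.
\end{proof}

\subsection{Descent along a family of barriers}

\begin{lem}
\label{descent}
Let $Y$ be compact metrizable with $\dim Y\le m<n$. Let $u_1,\ldots,u_l$ be $k$-barriers, let $\rho_1,\ldots,\rho_l$ be a continuous partition of unity on $Y$, and put $u_y=\sum_i\rho_i(y)u_i$. Then there is a null-homotopic map $g\colon Y\to S^n$ such that $u_y(g(y),0)<1$ for all $y\in Y$.
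\end{lem}

\begin{proof}
Choose $\theta>0$ with $u_i(\cdot,\theta)\le1/2$ for all $i$. For a large integer $J$ put $\tau=\theta/J$ and $\delta=\sqrt{2k\tau}$. For a unit vector $v\in T_aS^n$ and $\tau\le t\le\theta$, Taylor's formula gives
\begin{multline}
\label{taylor}
u_y(a\cos\delta+v\sin\delta,\,t-\tau)-u_y(a,t)\\
=\delta\langle\nabla u_y,v\rangle+\tau\bigl(k\nabla^2u_y(v,v)-\partial_tu_y\bigr)+o(\tau).
\end{multline}
The derivatives are taken at $(a,t)$. The remainder is uniform in $y,a,v,t$, because the derivatives of the finitely many $u_i$ are uniformly continuous on $S^n\times[0,\theta]$.

We construct maps $g_0,\ldots,g_J\colon Y\to S^n$, starting with a constant map $g_0$. Suppose $g_j$ is given and $j<J$. At the point $(a,t)=(g_j(y),\theta-j\tau)$ put
$$
w(y)=\nabla u_y,\qquad Q(y)=k\nabla^2u_y-(\partial_tu_y+\tau)I.
$$
The operator $Q(y)$ acts on $T_aS^n$, and we extend it by zero on $\mathbb Ra$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\nabla^2u_y$. Since $u_y$ is a barrier,
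$$
k\lambda_k\le\lambda_1+\dots+\lambda_k\le\partial_tu_y.
$$
So $Q(y)$ has at least $n-k+1=m+1$ negative eigenvalues. Lemma~\ref{direction} with $\eta=\tau$ gives a continuous field of unit vectors $v(y)\in T_{g_j(y)}S^n$ with $\langle w,v\rangle\le\tau$ and $\langle Qv,v\rangle<0$. Put
$$
g_{j+1}(y)=g_j(y)\cos\delta+v(y)\sin\delta.
$$
This map is homotopic to $g_j$, and the right-hand side of \eqref{taylor} is at most $\delta\tau+\tau^2+o(\tau)=o(\tau)$. Summing over $j$ we obtain $u_y(g_J(y),0)\le1/2+J\,o(\tau)$, which is less than $1$ for large $J$.
\end{proof}

\subsection{Maps to manifolds of the same dimension}

The next lemma is a form of the standard argument for Alexandrov's width theorem.

\begin{lem}
\label{equidim}
Let $h\colon S^n\to Y$ be a continuous map to a connected $n$-manifold. If no fiber of $h$ carries a $0$-balanced measure, then $h$ is a homotopy equivalence.
\end{lem}

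\begin{proof}
No fiber has the origin in its convex hull. So every fiber lies in an open hemisphere, which by compactness also contains all nearby fibers. A partition of unity gives a continuous map $w\colon h(S^n)\to\mathbb R^{n+1}$ with $\langle w(h(x)),x\rangle>0$ for all $x$. Extend $w$ without zeros to a connected open neighborhood $V$ of $h(S^n)$, and put $g=w/|w|$. Then $g\circ h$ is homotopic to the identity.

It follows that $H_n(V;\mathbb Z)\ne0$. Hence $V$ is a closed orientable manifold, $V=Y$, and $\deg h=\pm1$. For $n=1$ this finishes the proof. For $n\ge2$, recall that a map of degree $\pm1$ is surjective on the fundamental group and on homology. Thus $Y$ is simply connected, $h$ is an isomorphism on homology, and Whitehead's theorem applies.
\end{proof}

\section{Analytic facts}

\subsection{The heat flow of a convex function}

On functions of one coordinate $\xi$, the Laplacian of $S^d$ acts as
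$$
\Lambda_d=(1-\xi^2)\partial_\xi^2-d\,\xi\,\partial_\xi.
$$
This operator does not raise the degree of a polynomial, and differentiation gives
\begin{equation}
\label{commute}
(\Lambda_kq)'=(\Lambda_{k+2}-k)q',\qquad(\Lambda_kq)''=(\Lambda_{k+4}-2k-2)q''.
\end{equation}

\begin{lem}
\label{heat}
Let $k\ge1$, let $q$ be a polynomial convex on $[-1,1]$, and put $q_t=e^{t\Lambda_k}q$. Then $q_t\to\int q(a_0)\,d\sigma_k(a)$ uniformly on $[-1,1]$ as $t\to\infty$. The function $\beta(t)=\min_{[-1,1]}q_t''$ is continuous, nonnegative and integrable on $[0,\infty)$, and
$$
\int_0^\infty\beta(t)\,dt\ge\kappa_k\int_{-1}^1q''(\xi)\omega(\xi)\,d\xi,
$$
where $\kappa_k>0$ depends only on $k$.
\end{lem}

\begin{proof}
The first claim is the convergence of the heat flow on $S^k$ to the mean value. By \eqref{commute}, $e^{2(k+1)t}q_t''$ is the heat flow on $S^{k+4}$ of the nonnegative function $q''$. It is therefore nonnegative and bounded. The heat kernel of $S^{k+4}$ has a positive lower bound for $t\ge1$. So for such $t$ this flow is at least a constant, depending only on $k$, times the mean of $q''$ over $S^{k+4}$. It remains to note that a coordinate on $S^{k+4}$ has density proportional to $\omega$.
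\end{proof}

\subsection{An evolution of kernels adapted to a tube}

The equation in the next lemma is chosen so that the failure of $K_t(\langle x,a\rangle)$ to solve the heat equation in $a\in S^n\cap\Pi$ has one sign for $x\in T_c(\Pi)$ and the opposite sign for all other $x$.

\begin{lem}
\label{evolution}
Let $k\ge1$ and $0<c<1$. Let $K$ be a polynomial convex on $[-1,1]$, and let $\beta$ be the function from Lemma~\ref{heat} for $q(\xi)=K(c\xi)$. There is a function $K_t(s)$ of class $C^1$ on $[-1,1]\times[0,\infty)$ such that:

1) $K_0=K$, and $K_t\to\psi(c)$ uniformly as $t\to\infty$.

2) Off the curves $|s|=c$ and $|s|=ce^{kt}$, the derivative $K_t''(s)$ is jointly continuous, nonnegative, and bounded for bounded $t$, and
$$
\partial_tK_t=(c^2-s^2)_+K_t''-ksK_t'.
$$

3) $c^2K_t''(s)\ge\beta(t)$ for $|s|<c$.
\end{lem}

\begin{proof}
Define functions $F_\pm$ on $(0,1]$ by
$$
F_\pm(r)=K(\pm r)\quad(c\le r\le1),\qquad F_\pm(ce^{-kt})=q_t(\pm1)\quad(t\ge0),
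$$
and put
$$
K_t(s)=q_t(s/c)\quad(|s|\le c),\qquad K_t(\pm s)=F_\pm(se^{-kt})\quad(c\le s\le1).
$$
The differential equation holds on each piece by construction, and claims 1 and 3 follow from Lemma~\ref{heat}. We have to check that the first derivatives match and that $F_\pm$ are convex. By symmetry it is enough to consider $F_+$.

The equation for $q_t$ and \eqref{commute} give
$$
\partial_tq_t(1)=-kq_t'(1),\qquad\partial_tq_t'(1)=-(k+2)q_t''(1)-kq_t'(1).
$$
Differentiating the definition of $F_+$ in $t$, we obtain successively
$$
F_+'(ce^{-kt})=\frac{e^{kt}}{c}\,q_t'(1),\qquad F_+''(ce^{-kt})=\frac{k+2}{kc^2}\,e^{2kt}q_t''(1)\ge0.
$$
The first formula at $t=0$ shows that $F_+$ is $C^1$ at $r=c$. For general $t$ it shows that the two one-sided values of $K_t'(c)$ agree. The second formula, together with the convexity of $K$, shows that $F_+$ is convex.
\end{proof}

\subsection{Measures on the equator}

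We write $\|\cdot\|$ for the norm of $L^2(\mu)$.

\begin{lem}
\label{unique}
1) If $\nu$ is a signed measure on $S^n$ and $\exp*\,\nu=0$, then $\nu=0$.

2) If $\sigma$ is a probability measure on $S^k$ and $\|\exp*\,\sigma\|\le\|\exp*\,\sigma_k\|$, then $\sigma=\sigma_k$.
\end{lem}

\begin{proof}
In the first claim all moments of $\nu$ vanish, because
$$
0=\int(\exp*\,\nu)\,d\nu=\sum_{j\ge0}\frac1{j!}\left|\int a^{\otimes j}\,d\nu(a)\right|^2.
$$
For the second claim, note that the function $a\mapsto\int e^{\langle x,a\rangle}(\exp*\,\sigma_k)(x)\,d\mu(x)$ is $O(k+1)$-invariant, hence constant on $S^k$. So $\exp*\,(\sigma-\sigma_k)$ is orthogonal to $\exp*\,\sigma_k$. By the assumption and the Pythagorean theorem it vanishes, and the first claim applies.
\end{proof}

\section{Proof of Theorem~\ref{existence}}

We may replace $Y$ by the compact set $h(X)$. Suppose that for every $z\in Y$ some $k$-barrier $u$ is positive on $\pi(h^{-1}(z))\times\{0\}$. After multiplication by a constant it is greater than $1$ there. By compactness of $X$, we then have $u(\pi(x),0)>1$ whenever $h(x)$ lies in a suitable neighborhood of $z$. Take a finite cover of $Y$ by such neighborhoods and a subordinate partition of unity. We get a family $u_y$ as in Lemma~\ref{descent} with
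$$
u_{h(x)}(\pi(x),0)>1\quad\text{for all }x\in X.
$$
The map $g$ from that lemma satisfies $u_{h(x)}(g(h(x)),0)<1$, so $g(h(x))\ne\pi(x)$ for all $x$. Therefore $\pi$ is homotopic to $-g\circ h$, which is null-homotopic. This is a contradiction.

Hence for some $Z=\pi(h^{-1}(z))$ the convex cone
$$
\{u(\cdot,0)|_Z: u\text{ is a $k$-barrier}\}\subset C(Z)
$$
does not meet the open cone of positive functions. By the Hahn--Banach theorem, some nonzero continuous functional is nonpositive on the first cone and nonnegative on the second. After normalization it is a $k$-balanced probability measure on $Z$. \qed

\section{Proof of Theorem~\ref{comparison}}

\subsection{The case $k\ge1$}

Both $\omega$ and $\omega'$ vanish at $\pm1$, and $\omega''$ is integrable. So $I_c(K)=\int_{-1}^1K(c\xi)\omega''(\xi)\,d\xi$, and every term of \eqref{comp} is continuous under uniform convergence of $K$. The Bernstein polynomials of a convex function are convex, so we may assume that $K$ is a polynomial.

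Take $K_t$ from Lemma~\ref{evolution}. For a measurable set $B\subseteq S^n$ put
$$
f_B(a,t)=\int_B\bigl(K_t(\langle x,a\rangle)-\lambda\bigr)\,d\mu(x).
$$
The functions $K_t'$ are uniformly Lipschitz for bounded $t$. For fixed $(a,t)$, the point $(\langle x,a\rangle,t)$ lies off the exceptional curves for almost every $x$. By dominated convergence we may differentiate under the integral twice in $a$ or once in $t$, and the derivatives are continuous. Also $f_B\to0$ uniformly as $t\to\infty$.

Fix $a\in S^n$ and a $k$-dimensional subspace $L\subset T_aS^n$. Put $\Pi=\mathbb Ra\oplus L$ and $s=\langle x,a\rangle$. For a unit vector $v\in T_aS^n$, the Hessian of $K_t(\langle x,\cdot\rangle)$ takes the value $\langle x,v\rangle^2K_t''(s)-sK_t'(s)$. Its trace on $L$ is therefore $(|x_\Pi|^2-s^2)K_t''(s)-ksK_t'(s)$, and
\begin{equation}
\label{defect}
(\partial_t-\tr_L\nabla^2)f_B=\int_BE\,d\mu,\qquad E(x)=\bigl(\max\{c^2,s^2\}-|x_\Pi|^2\bigr)K_t''(s).
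\end{equation}
Note that $|s|\le|x_\Pi|$. So $E\le0$ on $T_c(\Pi)$. Outside $T_c(\Pi)$ we have $|s|\le c$, and almost everywhere
$$
E(x)\ge\beta(t)\left(1-\frac{|x_\Pi|^2}{c^2}\right)\ge0.
$$

By symmetry, the value $\varphi(t)=f_{T_c(\Pi)}(a,t)$ is the same for all pairs $(\Pi,a)$ with $a\in S^n\cap\Pi$. Averaging over $a\in S^k$ gives
$$
\varphi(0)=\int_{T_c}(K*\sigma_k-\lambda)\,d\mu.
$$
The function $f_{T_c(\Pi)}(\cdot,t)$ is constant on the totally geodesic sphere $S^n\cap\Pi$, so its Hessian vanishes on $L$. Thus \eqref{defect} gives $\varphi'(t)=\int_{T_c(\Pi)}E\,d\mu$, and
$$
(\partial_t-\tr_L\nabla^2)(f_A-\varphi)=\int_{A\setminus T_c(\Pi)}E\,d\mu-\int_{T_c(\Pi)\setminus A}E\,d\mu\ge\beta(t)D_c(A).
$$
This holds for all $a$, $t$ and $L$. Consequently
$$
u(a,t)=f_A(a,t)-\varphi(t)+D_c(A)\int_t^\infty\beta(t')\,dt'
$$
is a $k$-barrier. Since $\sigma$ is $k$-balanced,
$$
\int_A(K*\sigma-\lambda)\,d\mu+D_c(A)\int_0^\infty\beta(t)\,dt\le\varphi(0).
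$$
Lemma~\ref{heat} now gives \eqref{comp}.

\subsection{The case $k=0$}

Let $\ell$ be the affine function that agrees with $K$ at $\pm c$. Then $\ell(0)=\lambda$, so $\ell*\sigma=\ell*\sigma_0=\lambda$. By convexity, $K(s)\ge\ell(s)$ for $|s|\ge c$. For $s=c\xi$ with $|\xi|\le1$, the Green function of the interval gives
$$
\ell(s)-K(s)=\frac12\int_{-1}^1(1+\min\{\xi,\eta\})(1-\max\{\xi,\eta\})\,dq'(\eta)\ge\frac18(1-\xi^2)I_c(K).
$$
Hence for every $a\in S^n$
$$
\int_A(K-\ell)(\langle x,a\rangle)\,d\mu(x)+\frac18I_c(K)D_c(A)\le\int_{T_c(\mathbb Ra)}(K-\ell)(\langle x,a\rangle)\,d\mu(x).
$$
The right-hand side does not depend on $a$ and equals $\int_{T_c}(K*\sigma_0-\lambda)\,d\mu$. Integration with respect to $\sigma$ gives \eqref{comp} with $\kappa_0=1/8$. \qed

\section{Proof of Theorem~\ref{main} and Corollary~\ref{capacity}}

Some fiber $Z$ carries a $k$-balanced measure $\sigma$. For $m<n$ this is Theorem~\ref{existence} with $\pi$ the identity, and for $m=n$ it is Lemma~\ref{equidim}. We keep this $Z$ and $\sigma$ in this section and the next.

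\subsection{The inequality}

The formula for $\psi$ defines an even convex function on $[-1,1]$, so $\psi$ is nondecreasing on $[0,1]$. We have $K*\sigma_k(x)=\psi(|x_\Pi|)$ for $\Pi=\mathbb R^{k+1}$. The functions $K*\sigma$ and $K*\sigma_k$ have the same mean, so
\begin{align*}
\Gamma(\lambda)&:=\int(K*\sigma_k-\lambda)_+\,d\mu-\int(K*\sigma-\lambda)_+\,d\mu\\
&\phantom{:}=\int(\lambda-K*\sigma_k)_+\,d\mu-\int(\lambda-K*\sigma)_+\,d\mu.
\end{align*}
Theorem~\ref{comparison}, applied to $A_c=\{K*\sigma>\psi(c)\}$, gives
\begin{equation}
\label{gap}
\Gamma(\psi(c))\ge\kappa_kI_c(K)D_c(A_c)\ge0\qquad(0<c<1).
\end{equation}
By continuity $\Gamma\ge0$ on $[\psi(0),\psi(1)]$. At the two endpoints this says that
\begin{equation}
\label{range}
\psi(0)\le K*\sigma\le\psi(1),
\end{equation}
so $\Gamma$ vanishes outside this interval. On a bounded interval, a convex $\Phi$ is an affine function plus a mixture of the functions $(\,\cdot-\lambda)_+$ with weight $d\Phi'(\lambda)$. Therefore
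$$
\int\Phi(K*\sigma_k)\,d\mu-\int\Phi(K*\sigma)\,d\mu=\int\Gamma(\lambda)\,d\Phi'(\lambda)\ge0.
$$

\subsection{The case of equality}

Suppose that equality holds, $\Phi$ is strictly convex and $K$ is not affine. Then the continuous function $\Gamma$ vanishes identically, so $K*\sigma$ and $K*\sigma_k$ have the same distribution.

For $c$ close to $1$ the kernel is not affine on $[-c,c]$. Hence $I_c(K)>0$ and $\psi(c)>\psi(0)$, and $\psi$ is strictly increasing on $[c,1]$. It follows that $\mu A_c=\mu T_c$, while $D_c(A_c)=0$ by \eqref{gap}. So $A_c$ coincides with some tube $T_c(\Pi_c)$ up to a null set, and by continuity $K*\sigma\ge\psi(c)$ on $S^n\cap\Pi_c$.

Let $\Pi$ be a limit point of $\Pi_c$ as $c\to1$. After a rotation we may assume $\Pi=\mathbb R^{k+1}$. Then $K*\sigma\ge\psi(1)$ on $S^k$, and
$$
\psi(1)\le\int K*\sigma\,d\sigma_k=\int K*\sigma_k\,d\sigma=\int\psi(|a_\Pi|)\,d\sigma(a).
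$$
Since $\psi<\psi(1)$ on $[0,1)$, the measure $\sigma$ is carried by $S^k$. Inequality \eqref{major} for the kernel $\exp$ and $\Phi(r)=r^2$, together with Lemma~\ref{unique}, gives $\sigma=\sigma_k$. \qed

\begin{rem}
For the projection $S^n\to\mathbb R^m$ to the last $m$ coordinates, $\sigma_k$ is the only measure on a fiber that satisfies all the inequalities \eqref{major}. Indeed, the kernel $K(s)=s$ forces the barycenter to be $0$, so the fiber is $S^k$, and Lemma~\ref{unique} applies. Thus none of the right-hand sides in Theorem~\ref{main} can be lowered.
\end{rem}

\subsection{Capacity and entropy}

Apply \eqref{range} to the convex kernel $K(s)=(2-2s+\eta)^{-\alpha/2}$ and let $\eta\to+0$. For any $x\in S^n$ and $x'\in S^k$ we get
$$
\int|x-a|^{-\alpha}\,d\sigma(a)\le\int|x'-a|^{-\alpha}\,d\sigma_k(a).
$$
So the Riesz energy of $\sigma$ is at most that of $\sigma_k$. The latter is the equilibrium measure of $S^k$, because the equilibrium measure is unique~\cite{la1972} and hence $O(k+1)$-invariant. This proves the claim on Riesz capacities. For the logarithmic capacity use $K(s)=-\log(2-2s+\eta)$.

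The Euclidean convolution of $\gamma_t$ with $\sigma$, evaluated at $Rx$ with $x\in S^n$, equals $K*\sigma(x)$ for the positive convex kernel
$$
K(s)=(2\pi t)^{-(n+1)/2}\exp\left(-\frac{R^2+1-2Rs}{2t}\right).
$$
Apply \eqref{major} with $\Phi$ equal to $r\log r$ or $r^p$ on the range of $K$, and integrate with respect to $R^n\,dR$. For $p=\infty$ use \eqref{range}. \qed

\section{Proof of Theorem~\ref{stable}}

Put $b=\cos\epsilon$, $K(s)=(s-b)_+$ and $A=U_\epsilon(Z)$, and take $b<c<1$. The function $K*\sigma$ vanishes outside $A$, so
$$
\int_AK*\sigma\,d\mu=\int_{S^n}K*\sigma_k\,d\mu\ge\int_{T_c}K*\sigma_k\,d\mu.
$$
Therefore \eqref{comp} implies
$$
\kappa_kI_c(K)D_c(A)\le\psi(c)\,(\mu A-\mu T_c).
$$
Put $r=b/c$. Then $I_c(K)=c\,\omega(r)$. The cap $\{a\in S^k:a_0\ge r\}$ has $\sigma_k$-measure at most $(1-r^2)^{k/2}$. This is trivial for $k=0$; for $k\ge1$ the cap lies on the boundary of its convex hull, which is contained in a ball of radius $\sqrt{1-r^2}$ in $\mathbb R^{k+1}$. Hence
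$$
0<\psi(c)\le c(1-r)(1-r^2)^{k/2}\le I_c(K).
$$
So $\mu A-\mu T_c\ge\kappa_kD_c(A)$. Letting $c\to b$ we obtain the required inequality. Inequality \eqref{waist} for $\epsilon\ge\pi/2$ follows by monotonicity.

Suppose that \eqref{waist} is an equality for some $\epsilon<\pi/2$. Then there is a great $k$-sphere $\Sigma=S^n\cap\Pi$ such that $\dist(x,\Sigma)\le\epsilon$ on the open set $U_\epsilon(Z)$. This forces $Z\subseteq\Sigma$, since otherwise we could leave this tube by moving from a point of $Z\setminus\Sigma$ away from $\Sigma$ by less than $\epsilon$.

If some $a\in\Sigma$ were not in $Z$, take a unit vector $e\perp\Pi$. The point $a\cos\epsilon+e\sin\epsilon$ is at distance greater than $\epsilon$ from $Z$. A small neighborhood of it misses $U_\epsilon(Z)$ and meets $U_\epsilon(\Sigma)$, so $\mu U_\epsilon(Z)<\mu U_\epsilon(\Sigma)$. This contradiction shows that $Z=\Sigma$. \qed

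\section{Proof of Theorem~\ref{counter}}

Put
$$
h(x)=(x_{k+1}-x_0^2,\,x_{k+2},\ldots,x_n),\qquad K^\delta(s)=\sinh s+\delta\cosh s.
$$
The kernel $K^\delta$ is increasing for $0<\delta<1$. We claim that it has the required property for all sufficiently small $\delta>0$.

Otherwise there are positive $\delta_j\to0$ and probability measures $\nu_j$ on fibers of $h$ with $\|K^{\delta_j}*\nu_j\|\le\|K^{\delta_j}*\sigma_k\|$. Odd and even functions are orthogonal, and $\sinh*\,\sigma_k=0$. So
$$
\|\sinh*\,\nu_j\|^2+\delta_j^2\|\cosh*\,\nu_j\|^2\le\delta_j^2\|\cosh*\,\sigma_k\|^2.
$$
A subsequence of $\nu_j$ converges weakly to a probability measure $\nu$, which is again carried by a fiber of $h$. It satisfies
$$
\sinh*\,\nu=0,\qquad\|\cosh*\,\nu\|\le\|\cosh*\,\sigma_k\|.
$$
Let $\bar\nu$ be the image of $\nu$ under $a\mapsto-a$. Then $\exp*\,(\nu-\bar\nu)=2\sinh*\,\nu=0$, so $\nu=\bar\nu$ by Lemma~\ref{unique}. Thus every point $a$ of the support of $\nu$ satisfies $h(a)=h(-a)$, which means $a\in S^k$. Moreover $\|\exp*\,\nu\|\le\|\exp*\,\sigma_k\|$, and Lemma~\ref{unique} gives $\nu=\sigma_k$. But $k\ge1$, so $x_0^2$ is not constant on $S^k$, and $\sigma_k$ is not carried by a fiber of $h$. \qed

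\begin{rem}
Theorem~\ref{counter} shows that convexity cannot be replaced by monotonicity. We do not determine exactly which individual kernels satisfy \eqref{major}.
\end{rem}

\end{document}
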